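\documentclass[oneside,12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,tikz,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{emp}[theorem]{}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\maxid}{\mathfrak{m}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\pit}{\pi^{\mathrm t}}

\begin{document}

\title[Resolution graphs of quotient singularities]
{Resolution graphs of quotient singularities in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
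We study the resolution graphs of the quotients of $k[[x,y]]$ by arbitrary finite groups in characteristic $p$. We determine the graphs of all normal surface singularities with finite tame local fundamental group, and call them $p$-spherical. Every quotient singularity has such a graph. Conversely, a singularity with $p$-spherical graph is a quotient singularity if it is weighted homogeneous, or if its nodes are sufficiently negative. For every finite $p$-group $G$ we obtain the complete list of star-shaped intersection matrices of $G$-quotient singularities. This list depends only on the order of $G$. We also exhibit $p$-spherical graphs for which no singularity admits a finite regular cover.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let a finite group $G$ act faithfully by $k$-automorphisms on $A:=k[[x,y]]$. We call $\Spec A^G$ a \emph{$G$-quotient singularity}. The action is allowed to be ramified in codimension $1$. A resolution with simple normal crossings has an intersection matrix $N$, a discriminant group $\Phi_N:=\operatorname{coker}(N)$, and a dual graph $\Gamma$, whose vertices $v$ are weighted by the self-intersection numbers $-s_v$. We ask which weighted graphs arise in this way.

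Over the complex numbers the answer is classical \cite{Mum}, \cite{Bri}. The quotient singularities are the normal singularities with finite local fundamental group. Their graphs are the chains, and the stars with three arms whose determinants form a platonic triple $(2,2,n)$, $(2,3,3)$, $(2,3,4)$, or $(2,3,5)$.

When $p$ divides $|G|$, the graph is still a tree of rational curves, and $\Phi_N$ is killed by $|G|$ (see \cite{Lor13}). Beyond such constraints, the literature consists mainly of explicit families \cite{Art75}, \cite{Pes}, \cite{IS}, \cite{Lor18}, \cite{Mit}, which show that there can be several nodes, and nodes of high valency. Lorenzini and Schr\"oer \cite{LS} posed the problem of characterizing the matrices $N$ for $G=\ZZ/p\ZZ$, and further matrices for this group are found in \cite{Lor25}. Artin \cite{Art77} asked whether a singularity with finite local fundamental group has a finite regular cover, and proved this for rational double points. Cutkosky and Srinivasan \cite{CS} gave a presentation of the prime-to-$p$ local fundamental group, and studied Artin's question for Brieskorn singularities.

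Our results hold for all $p$, and are stated in terms of the following invariants of a negative-definite tree $\Gamma$. A \emph{branch} at a vertex $v$ is a connected component $\Delta$ of $\Gamma\smallsetminus\{v\}$. Its \emph{root} $w$ is the vertex adjacent to $v$, and its \emph{subbranches} $\Delta_j$ are the components of $\Delta\smallsetminus\{w\}$. Define recursively
$$
\delta(\Delta):=\Big(s_w-\sum_j\delta(\Delta_j)\Big)^{-1}.
$$
Let $a(\Delta)$ be the denominator of this fraction, and let $d(\Delta)$ be the prime-to-$p$ part of $a(\Delta)$. We call $\Delta$ \emph{solid} if all its subbranches are solid and at most one of them has $d(\Delta_j)>1$. We call $\Gamma$ \emph{$p$-spherical} if it has a vertex $v$, called a \emph{center}, such that all branches $\Delta$ at $v$ are solid and
\begin{equation}\label{spherical}
\sum_\Delta\Big(1-\frac1{d(\Delta)}\Big)<2.
\end{equation}
Informally, $\Gamma$ becomes a chain or a platonic star after pruning solid branches whose denominators are powers of $p$.

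\medskip\noindent
{\bf Theorem (see \ref{thm.tame} and \ref{cor.necessary}).}
{\it A normal surface singularity has finite tame local fundamental group if and only if its graph is a $p$-spherical tree of rational curves. In particular, the graph of a quotient singularity is $p$-spherical, whatever the group $G$.}
\medskip

For graphs with one node the converse holds, and for $p$-groups we can say exactly which groups occur. Let $a_1,\dots,a_r$ be the denominators of the branches at $v$, to which we are free to add entries equal to $1$. Set $e(v):=s_v-\sum_\Delta\delta(\Delta)$ and
\begin{equation}\label{nu}
\nu(v):=\min\ e(v)\,\lcm(a_1,a_3,\dots,a_r)\,\lcm(a_2,a_3,\dots,a_r).
\end{equation}
The minimum is over the numberings for which $a_3,\dots,a_r$ are powers of $p$, and $\nu(v):=\infty$ if there is no such numbering.

\medskip\noindent
{\bf Theorem (see \ref{thm.graded} and \ref{cor.star}).}
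{\it Let $\Gamma$ be a negative-definite star-shaped tree with node $v$.
\begin{enumerate}[\rm (i)]
\item $\Gamma$ is the graph of a quotient singularity if and only if \eqref{spherical} holds.
\item Let $G$ be any finite $p$-group. Then $\Gamma$ is the graph of a $G$-quotient singularity if and only if $|\det N|$ is a power of $p$ and $\nu(v)\le |G|$.
\end{enumerate}
When the condition holds, every weighted homogeneous singularity with graph $\Gamma$ and rational central curve is such a quotient.}
\medskip

Thus Artin's question has a positive answer for all weighted homogeneous singularities, and the cover can be chosen to be Galois. Three questions raised in \cite{LS} are answered in Example \ref{ex.questions}. For graphs with several nodes we prove the following.

\medskip\noindent
{\bf Theorem (see \ref{thm.stable}).}
{\it Let $\Gamma$ be $p$-spherical, and assume that the numbers $e(v)$ at the nodes satisfy the explicit lower bounds \eqref{stable}. Then every singularity with graph $\Gamma$ and rational exceptional curves is a quotient singularity.}
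\medskip

One might now expect every $p$-spherical graph to occur. This is false: there is an obstruction that the tame fundamental group does not see.

\medskip\noindent
{\bf Theorem (see \ref{thm.obstruction}).}
{\it For every $p$ there is a $p$-spherical graph with four nodes such that no singularity with this graph has a finite regular cover.}
\medskip

We do not obtain a full classification of the graphs with several nodes: those that are $p$-spherical and fall under neither of the last two theorems remain undecided here. Nor do we determine when the action can be chosen free outside the origin.

Section \ref{sec.matrices} fixes the notation, and Section \ref{sec.tame} computes the tame fundamental group. Section \ref{sec.inseparable} converts purely inseparable covers into group actions. This is applied to weighted homogeneous singularities in Section \ref{sec.graded}, and to graphs with very negative nodes in Section \ref{sec.stable}. The obstruction is found in Section \ref{sec.obstruction}, by potential theory on a non-archimedean disc.

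\section{Intersection matrices and branches}\label{sec.matrices}

\begin{emp}
A \emph{singularity} is a scheme $X=\Spec B$, where $B$ is a complete normal noetherian local $k$-algebra of dimension two with residue field $k$. A \emph{cover} is a finite surjective $k$-morphism of singularities, and it is \emph{regular} if its source is isomorphic to $\Spec A$.

We let $X'\to X$ be a \emph{good} resolution, that is, one whose exceptional divisor $E=\sum E_v$ has simple normal crossings. A vertex $v$ of the dual graph $\Gamma$ is identified with the valuation defined by $E_v$. Its valency is denoted by $r_v$, and $v$ is a \emph{node} if $r_v\geq3$. If $E$ is a tree of rational curves and $X'$ is the minimal good resolution, then $s_v\ge2$ at each vertex that is not a node.
\end{emp}

\begin{emp}\label{harmonic}
Assume that $\Gamma$ is a tree. For a vertex $v$, let $Z_v$ be the exceptional $\QQ$-divisor with coefficient $1$ along $E_v$ such that $Z_v\cdot E_u=0$ for all $u\neq v$. By induction, the coefficient of $Z_v$ at the root of a branch $\Delta$ is $\delta(\Delta)$. This is the correction term of \cite[Section 2]{LS}. We have
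$$
e(v)=-Z_v\cdot E_v=-Z_v^2>0,\qquad |\det N|=e(v)\prod_\Delta|\det N_\Delta|,
$$
where $N_\Delta$ is the matrix of $\Delta$. In particular $s_v\ge e(v)$. The number $e(v)$ and the classes of the $\delta(\Delta)$ modulo $\ZZ$ do not change under blowing up. A branch created by blowing up has denominator $1$.

A branch containing no node of $\Gamma$ is called an \emph{arm}. An arm is solid and has $a(\Delta)=|\det N_\Delta|$. An arm of rational curves with $a(\Delta)=1$ can be blown down completely.

Let $g$ be a rational function on $X$ such that the strict transform of its divisor does not meet the branch $\Delta$ at $v$. On $\Delta$ the divisor of $g$ then agrees with $v(g)Z_v$. Hence \emph{$a(\Delta)$ divides $v(g)$}.
\end{emp}

\section{The tame fundamental group}\label{sec.tame}

Let $\pi(X)$ be the \'etale fundamental group of the punctured spectrum of $X$. Let $\pit(X)$ be the quotient classifying the covers that are tamely ramified along $E$. By Abhyankar's lemma, it does not depend on the good resolution.

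\begin{emp}\label{vankampen}
We recall the standard description of $\pit(X)$ when $E$ is a tree of rational curves (see \cite{GM}, and also \cite{CS}). Put $\widehat\ZZ':=\prod_{\ell\neq p}\ZZ_\ell$, and fix compatible roots of unity. Let $\Pi_v$ be the group classifying the covers, tamely ramified along $E$, of the formal completion $\widehat X_v$ of $X'$ along $E_v$. For an edge $vw$, the corresponding group of the complete local ring at $E_v\cap E_w$ is $I_{vw}=\widehat\ZZ'\gamma_v\oplus\widehat\ZZ'\gamma_w$, where $\gamma_v$ generates the inertia along $E_v$.

(a) \emph{The group $\pit(X)$ is the profinite fundamental group of the tree of groups $(\Pi_v,I_{vw})$.} Indeed, tame covers are finite \'etale covers of root stacks along $E$. By the Existence Theorem they can be computed on the reduced closed fiber, where they are glued from covers of the components.

(b) \emph{The element $\gamma_v$ is central in $\Pi_v$, and $\Pi_v/\langle\gamma_v\rangle$ is the tame fundamental group of $E_v$ minus the crossing points.} The neighbors $w$ give its inertia generators $\gamma_w$.

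(c) A tame Galois cover $C\to E_v$ of degree $n$, branched only at crossing points, defines a cover of $\widehat X_v$ and a normal subgroup $\Pi_C\subset\Pi_v$. This cover is regular, and on it $C^2=-ns_v$. At a point $P\in C$ of ramification index $i_P$ over $E_v\cap E_w$, the inertia generators are $\gamma_v$ and a conjugate of $i_P\gamma_w$. Let $\ell$ be prime to $p$. \emph{A character $\Pi_C\to\ZZ/\ell\ZZ$ with values $l$ and $l_P$ on these generators exists if and only if $\sum_Pl_P=lns_v$.} This is Kummer theory, since a line bundle on the cover is an $\ell$-th power exactly when $\ell$ divides its degree on $C$.

For $C=E_v$ we find that $\Pi_v^{\rm ab}$ is the $\widehat\ZZ'$-module generated by $\gamma_v$ and the $\gamma_w$, with the relation $s_v\gamma_v=\sum_w\gamma_w$. Hence $\pit(X)^{\rm ab}=\Phi_N\otimes\widehat\ZZ'$.
\end{emp}

The covers in the next lemma may have degree divisible by $p$. This is the reason for using the tame fundamental group rather than its prime-to-$p$ quotient.

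\begin{lemma}\label{lem.covers}
Let $c_1,\dots,c_r\in\PP^1_k$ be distinct points, and let $d_1,\dots,d_r\ge2$ be prime to $p$. Assume that $r\geq3$, or that $r=2$ and $d_1=d_2$. Then there is a Galois cover of $\PP^1_k$ that is branched only at the $c_i$, with ramification indices exactly $d_i$.
\end{lemma}

\begin{proof}
The case $r=2$ is clear. By taking composita and using Abhyankar's lemma, we reduce to the three points $0,\infty,1$. Choose Kummer characters $\alpha,\beta,\gamma$ of orders $d_1,d_2,d_3$, and a Kummer character $\rho$ with $\gamma=\beta\rho^2/\alpha$. If $\{1,\alpha\}$ meets $\{\rho,\beta\rho\}$, then $\gamma=\alpha^{\pm1}\beta^{\pm1}$, and there is a cyclic cover with the required indices.

Otherwise we use the hypergeometric sheaf of \cite[Theorem 8.4.2]{Katz}. For a prime $\lambda\nmid pd_1d_2d_3$, this is a tame lisse $\lambda$-adic sheaf of rank two on $\PP^1\smallsetminus\{0,\infty,1\}$. Its local monodromy has characters $\{1,\alpha\}$ at $0$ and $\{\rho,\beta\rho\}$ at $\infty$, and is a pseudoreflection with determinant $\gamma$ at $1$. The three inertia generators are semisimple, and their images in $\mathrm{PGL}_2$ have orders $d_1,d_2,d_3$. These orders are preserved by reduction modulo $\lambda$, and the reduced projective representation defines the cover.
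\end{proof}

\begin{lemma}\label{lem.solid}
Let $\Delta$ be a solid branch at $v$ with root $w$, and write $\delta(\Delta)=b/a$ in lowest terms. Then the profinite fundamental group of the subtree of groups on $\Delta$ is $I_{vw}/\langle\mu_\Delta\rangle$, where $\mu_\Delta:=a\gamma_w-b\gamma_v$.
\end{lemma}

\begin{proof}
Let $\Delta_j$ be the subbranches, with roots $w_j$ and $\delta(\Delta_j)=b_j/a_j$. Number them so that $a_j$ is a power of $p$ for $j\geq2$. By induction, the group in question is the quotient of $\Pi_w$ by the relations $\mu_{\Delta_j}$. Modulo the central element $\gamma_w$, it classifies tame covers of $\PP^1$ with at most two branch points, so it becomes procyclic. The group is therefore abelian, and we can compute it from \ref{vankampen}(c).

If there is no subbranch, the only relation is $s_w\gamma_w=\gamma_v$, as claimed. Otherwise, since $p$ is a unit in $\widehat\ZZ'$, we can eliminate $\gamma_{w_j}=(b_j/a_j)\gamma_w$ for $j\geq2$. We then eliminate $\gamma_{w_1}$ using $s_w\gamma_w=\gamma_v+\sum\gamma_{w_j}$. The remaining relation is
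$$
a_1\big(\delta(\Delta)^{-1}\gamma_w-\gamma_v\big)=0.
$$
Its coefficients generate the unit ideal of $\ZZ[1/p]$, because the first is congruent to $-b_1$ modulo $a_1$. So the left-hand side is a unit multiple of $\mu_\Delta$.
\end{proof}

\begin{theorem}\label{thm.tame}
Let $X$ be a singularity, and let $\Gamma$ be the graph of a good resolution.
\begin{enumerate}[\rm (i)]
\item The group $\pit(X)$ is finite if and only if all $E_v$ are rational and $\Gamma$ is a $p$-spherical tree. In this case, every vertex whose branches are all solid is a center.
\item If $\pit(X)$ is finite, its order is prime to $p$. It is then trivial if and only if $|\det N|$ is a power of $p$ and at most two branches at a center have $d(\Delta)>1$.
\end{enumerate}
\end{theorem}

\begin{proof}
The group $\pit(X)$ maps onto $\pi_1(X')=\pi_1(E)$, which is infinite unless $E$ is a tree of rational curves. So assume that it is such a tree. Each edge divides $\Gamma$ into two branches. Call the edge \emph{essential} if neither of them is solid.

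\emph{Suppose first that no edge is essential.} Orient each edge away from a solid side. At a sink, all branches are solid. Let $v$ be any vertex with this property, and let $d_i$ be the numbers $d(\Delta)$ of its branches. By Lemma \ref{lem.solid}, the element $\gamma_v$ is central in $\pit(X)$. The quotient $T$ by $\langle\gamma_v\rangle$ classifies the covers of $E_v$ whose ramification indices divide the $d_i$.

If \eqref{spherical} fails, Lemma \ref{lem.covers} and the Riemann--Hurwitz formula give such a cover of positive genus. Its \'etale covers show that $T$ is infinite. If \eqref{spherical} holds and at most two $d_i$ exceed $1$, then $T$ is cyclic of order prime to $p$. In the remaining case the $d_i>1$ form a platonic triple. Lemma \ref{lem.covers} gives a cover of genus zero, which is universal, and Riemann--Hurwitz gives $|T|=2n$, $12$, $24$, or $60$. This number is prime to $p$ because the $d_i$ are.

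When $T$ is finite, the transfer $\pit(X)\to\langle\gamma_v\rangle$ is the map $g\mapsto g^{|T|}$. It factors through the finite group $\pit(X)^{\rm ab}$. Hence $\gamma_v$ has finite order, necessarily prime to $p$. If $T$ is cyclic, then $\pit(X)$ is abelian and equals $\Phi_N\otimes\widehat\ZZ'$. This proves (i) and (ii) in the present case.

\emph{Suppose now that some edge is essential.} Every branch contained in a solid branch is solid. So $\Gamma$ is not $p$-spherical, and the essential edges form a subtree $\Gamma_0$. The other edges at the vertices of $\Gamma_0$ lead to solid branches. At a terminal vertex of $\Gamma_0$, at least two of these solid branches have $d>1$, since otherwise the essential edge would have a solid side. We show that $\pit(X)$ is infinite by gluing finite quotients, following the method of Hempel \cite{Hem} for $3$-manifolds.

Fix a prime $\ell\ne p$ that divides no denominator. Let $v\in\Gamma_0$, and let $\Delta_j$ be its solid branches, with invariants $\delta_j$ and $d_j$. By Lemma \ref{lem.covers}, there is a Galois cover $C\to E_v$ with index $\ell$ at the essential edges and index $d_j$ at $\Delta_j$. Its degree $n$ is divisible by $\ell$. In \ref{vankampen}(c) take $l=1$, with $l_P=0$ over the essential edges and $l_P=d_j\delta_j$ over $\Delta_j$. Both $\sum l_P=n\sum\delta_j$ and $ns_v$ vanish modulo $\ell$, so we get a character $\chi$ of $\Pi_C$.

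Let $G_v$ be the quotient of $\Pi_v$ by the largest normal subgroup contained in $\ker\chi$. This is a finite group in which every $\mu_{\Delta_j}$ is trivial. For each essential edge $vw$, the kernel of $I_{vw}\to G_v$ is exactly $\ell I_{vw}$.

The groups $G_v$ thus form a tree of finite groups over $\Gamma_0$, with injective edge groups $(\ZZ/\ell\ZZ)^2$. At each terminal vertex the edge group is a proper subgroup, because some $d_j>1$ divides $|G_v|$. The fundamental group of this tree of groups is therefore infinite. It is virtually free \cite[II.2.6]{Trees}, hence residually finite. By \ref{vankampen}(a) and Lemma \ref{lem.solid}, its profinite completion is a quotient of $\pit(X)$.
\end{proof}

\begin{corollary}\label{cor.necessary}
If $X$ has a regular cover, and in particular if $X$ is a quotient singularity, then its graph is a $p$-spherical tree of rational curves.
\end{corollary}

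\begin{proof}
As observed in \cite{Art77}, the group $\pi(X)$ is finite. Indeed, by purity, the regular cover dominates every connected \'etale cover of the punctured spectrum.
\end{proof}

\section{From inseparable covers to group actions}\label{sec.inseparable}

In \cite[Theorem 5.3]{LS}, finite determinacy is used to turn certain equations $z^p=f(x,y)$ into equations of $\ZZ/p\ZZ$-quotients. We also use a perturbation, but we keep the singularity fixed and perturb the multiplication on its cover.

\begin{proposition}\label{pro.perturb}
Let a finite group $H$ act faithfully on $A$, and let $\Spec A^H\to X$ be a purely inseparable cover of degree $q$.
\begin{enumerate}[\rm (i)]
\item $X$ is a $(P\times H)$-quotient singularity for some finite $p$-group $P$.
\item If $H$ is trivial, then $X$ is a $P$-quotient singularity for every finite $p$-group $P$ with $|P|\geq q$.
\end{enumerate}
\end{proposition}

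\begin{proof}
Let $L\subset M\subset K$ be the fraction fields of $B\subset A^H\subset A$. If $L\subset M^p$, we replace $A$ by $A^p$, which lowers $q$. So we may assume that $L\not\subset M^p$.

In case (ii) we can also arrange that $q=|P|$. Indeed, the fraction fields of $k[[x,y^p]]$ and $k[[x^p,y]]$ intersect in $M^p$. So the condition $L\not\subset M^p$ persists when $A$ is replaced by a suitable one of $k[[x^{1/p},y]]$ and $k[[x,y^{1/p}]]$, and this multiplies $q$ by $p$. In case (i), let $P$ be any group of order $q$.

Since $[M:M^p]=p^2$, we have $[M:LM^p]\le p$. Hence $M=L(\theta)$ for some nonzero $\theta\in A^H$, and $b:=\theta^q$ lies in $B$. As $M/L$ is purely inseparable, $K=L'\otimes_LM$ for a Galois extension $L'/L$ with group $H$. Put $B':=A\cap L'$, and choose $0\neq h\in B$ with $hA\subset B'[\theta]$. Choose $0\neq\eta\in\maxid_B^2$, and set $\epsilon:=h^2\eta$.

Every finite $p$-group is a Galois group over $k((t))$, because the maximal pro-$p$ Galois group of this field is free of infinite rank \cite[II.2.2]{CG}. For a suitable uniformizer $t$, an extension with group $P$ is given by an Eisenstein polynomial $Z^q+\sum_{0<i<q}c_i(t)Z^i-t$. Make the base change $k[[t]]\to B$, $t\mapsto\epsilon^qb$, and substitute $Z=\epsilon T$. We obtain a Galois algebra $L[T]/(f)$ with group $P$, where
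$$
f:=T^q+\sum_{0<i<q}\epsilon^{i-q}c_i(\epsilon^qb)\,T^i-b\ \equiv\ T^q-b\pmod{\epsilon B[T]}.
$$
Then $K^*:=L'[T]/(f)$ is a Galois algebra over $L$ with group $P\times H$.

Identify $K^*$ with $K$ as an $L'$-vector space, through $T^i\mapsto\theta^i$ for $0\le i<q$. This gives a second product $*$ on $K$. On $B'[\theta]$ the two products agree modulo $\epsilon B'[\theta]$. For $\alpha,\beta\in A$ we therefore have
$$
\alpha*\beta-\alpha\beta\in h^{-2}\epsilon A=\eta A.
$$
Thus $A^*:=(A,*)$ is a finite $B$-subalgebra of $K^*$, and $A^*/\eta A^*=A/\eta A$ as rings. It follows that $A^*$ is complete local of dimension two. Its embedding dimension is two, because $\eta\in\maxid_B^2$. So $A^*\cong k[[x,y]]$. In particular $K^*$ is a field, and $A^*$ is the integral closure of $B$ in it. Hence $P\times H$ acts on $A^*$ with ring of invariants $B$.
\end{proof}

\begin{corollary}\label{cor.platonic}
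Let $X_1\to X$ be a purely inseparable cover. Assume that $X_1$ has rational exceptional curves, and that its graph is a chain, or a star with three arms whose determinants are prime to $p$ and form a platonic triple. Then $X$ is a $(P\times H)$-quotient singularity, where $P$ is a $p$-group and $|H|$ is prime to $p$.
\end{corollary}

\begin{proof}
The singularity $X_1$ is rational by the criterion of \cite{Art66}. A rational singularity with such a graph is $F$-regular \cite[Theorem 1.1]{Hara}. An $F$-regular surface singularity is the quotient of $\Spec A$ by a finite linearly reductive subgroup scheme $\mathcal G\subset\mathrm{GL}_2$ \cite[\S1.7]{LMM}. Write $\mathcal G=\mathcal G^0\rtimes H$ with $H=\mathcal G(k)$, a group of order prime to $p$. The extension $A^{\mathcal G}\subset A^H$ is purely inseparable, so Proposition \ref{pro.perturb} applies.
\end{proof}

\section{Weighted homogeneous singularities}\label{sec.graded}

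We start with a lower bound for the order of the group, valid for all graphs.

\begin{proposition}\label{pro.bound}
Let $G$ be a $p$-group, and let $X$ be a $G$-quotient singularity. Then $|\det N|$ is a power of $p$, and $|G|\geq\nu(v)$ for every vertex $v$.
\end{proposition}

\begin{proof}
Taking norms shows that $|G|$ kills the class group of $X$, which maps onto $\Phi_N$. This gives the first assertion.

Let $w$ be a valuation of $\Frac A$ over $v$, with ramification index $\varepsilon$ and residue degree $\varphi$. Then $\varepsilon\varphi$ divides $|G|$. Let $Y\to\Spec A$ be the normal modification whose exceptional curves are the conjugates of $E_w$; it exists by \cite[Theorem 27.1]{Lip}. The quotient $Y/G$ is obtained from $X'$ by contracting the branches at $v$ to distinct points of $E_v$. Let $\psi:Y\to Y/G$ be the quotient map. We use Mumford's rational intersection numbers, so that $E_v^2=-e(v)$ on $Y/G$.

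\emph{We claim that there are points $P_1,P_2\in E_w$ with distinct images such that, at all other points of $E_w$, the surface $Y$ is regular, and such that $E_w$ meets its other conjugates only at $P_2$.} This is clear if $w$ is the $\maxid_A$-adic valuation. Otherwise let $P_2$ be the center of that valuation on $Y$. It is fixed by $G$, so it lies on all conjugates of $E_w$. Two conjugates cannot meet a second time, since the graph of a resolution of $Y$ is a tree. Next, $E_w$ is the last curve in a sequence of blow-ups of points, and there it meets at most two earlier curves. One of the resulting branches contains the first exceptional curve, and corresponds to $P_2$. So $Y$ has at most one singular point on $E_w\smallsetminus\{P_2\}$, and the claim follows.

Number the branches at $v$ so that $\Delta_1$ and $\Delta_2$ are contracted to $\psi(P_1)$ and $\psi(P_2)$. If there is no such branch, the corresponding $a_i$ is $1$. Consider the Weil divisors on $Y$ that meet the exceptional locus only at $P_1$. Their intersection numbers with $E_w$ form a finitely generated subgroup of $\QQ$ containing $1$, say $\frac1m\ZZ$.

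A curve germ transversal to the root of $\Delta_i$ gives a divisor $D_i$ on $Y/G$ with $D_i\cdot E_v=\delta(\Delta_i)$. By the projection formula, $\psi^*D_i\cdot E_w=\varphi\,\delta(\Delta_i)$. This number lies in $\ZZ$ for $i\geq3$, and in $\frac1m\ZZ$ for $i=1$. So $a_3,\dots,a_r$ divide $\varphi$ and are powers of $p$, and
$$
\varphi m\geq\lcm(a_1,a_3,\dots,a_r).
$$

Now take a divisor $D$ at $P_1$ with $D\cdot E_w=1/m$. On $\Spec A$ it is the divisor of a rational function, whose norm we call $g$. The divisor of $g$ on $Y/G$ is $\psi_*D+v(g)E_v$. Intersecting with $E_v$ gives $\varepsilon/m=v(g)e(v)$. By \ref{harmonic}, the positive integer $v(g)$ is divisible by $a_2,\dots,a_r$. Thus
$$
\varepsilon/m\geq e(v)\lcm(a_2,a_3,\dots,a_r).
$$
The product of the two inequalities gives $|G|\ge\varepsilon\varphi\geq\nu(v)$.
\end{proof}

A singularity is \emph{weighted homogeneous} if it is the completion of a positively graded normal $k$-algebra. By \cite{Dem}, such an algebra has the form
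$$
R(C,D):=\bigoplus_{n\ge0}H^0(C,\lfloor nD\rfloor),
$$
where $C$ is a smooth projective curve and $D$ is a $\QQ$-divisor of positive degree. Write $D=D_0-\sum\delta_ic_i$, with $D_0$ integral, distinct points $c_i$, and $0<\delta_i<1$. The relative spectrum of $\bigoplus\calO_C(\lfloor nD\rfloor)$ has only toric singularities. Resolving them gives, in any characteristic, the resolution described in \cite{Pin}. It has a central curve $E_v\cong C$ with $e(v)=\deg D$, and an arm $\Delta_i$ with $\delta(\Delta_i)=\delta_i$ at each point $c_i$.

\begin{theorem}\label{thm.graded}
Let $X$ be the singularity defined by $R(C,D)$.
\begin{enumerate}[\rm (i)]
\item The following are equivalent: {\rm (a)} $X$ is a quotient singularity; {\rm (b)} $X$ has a regular cover; {\rm (c)} $\pi(X)$ is finite; {\rm (d)} $C\cong\PP^1$ and \eqref{spherical} holds at $v$.
\item Let $G$ be a finite $p$-group. Then $X$ is a $G$-quotient singularity if and only if $C\cong\PP^1$, $|\det N|$ is a power of $p$, and $\nu(v)\le|G|$.
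\end{enumerate}
\end{theorem}

\begin{proof}
The implications (a)$\Rightarrow$(b)$\Rightarrow$(c)$\Rightarrow$(d) follow from Section \ref{sec.tame}. The conditions in (ii) are necessary by Proposition \ref{pro.bound}.

Let $C=\PP^1$, let $f$ be a power of $p$, and let $F:\PP^1\to\PP^1$ be the $k$-linear Frobenius map of degree $f$. The inclusion $R(\PP^1,D)\subset R(\PP^1,F^*D)$ defines a purely inseparable cover $X_1\to X$ of degree $f$. The divisor $F^*D$ has degree $fe(v)$ and denominators $a_i':=a_i/\gcd(a_i,f)$. For large $f$ we have $a'_i=d(\Delta_i)$, and Corollary \ref{cor.platonic} gives (d)$\Rightarrow$(a).

For (ii), choose a numbering that attains the minimum in \eqref{nu}, and take $f:=\lcm(a_3,\dots,a_r)$. Then $F^*D$ has at most two non-integral coefficients. So $X_1$ is toric, of the form $\Spec A^{\mu_n}$, where $n=fe(v)a_1'a_2'$ is the determinant of its chain. We have $fn=\nu(v)$. This number differs from $|\det N|=e(v)\prod a_i$ by a power of $p$, so it is itself a power of $p$. Hence $\Spec A\to X$ is purely inseparable of degree $\nu(v)$, and Proposition \ref{pro.perturb}(ii) applies.
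\end{proof}

\begin{corollary}\label{cor.star}
A negative-definite star-shaped tree with node $v$ is the graph of a quotient singularity if and only if \eqref{spherical} holds at $v$. It is the graph of a $G$-quotient singularity for a given finite $p$-group $G$ if and only if $|\det N|$ is a power of $p$ and $\nu(v)\leq|G|$.
\end{corollary}

\begin{proof}
The conditions are necessary by Section \ref{sec.tame} and Proposition \ref{pro.bound}. They are sufficient by Theorem \ref{thm.graded}, since every such tree is the graph of a good resolution of some $R(\PP^1,D)$.
\end{proof}

\begin{example}\label{ex.questions}
Let $a,b\geq2$ be coprime and prime to $p$. The singularity $x^a+y^b+z^{p^n}=0$ has denominators $a,b,p^n$ and $e(v)=1/(abp^n)$. Its discriminant group is trivial, while $\nu(v)=p^n$. It is therefore a quotient by a $p$-group $G$ exactly when $|G|\geq p^n$, and no smaller $p$-group produces its graph.

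Lorenzini and Schr\"oer ask whether the following arise from $\ZZ/p\ZZ$-quotients: the Hirzebruch--Jung chains of determinant $p$; the singularities $z^p+x^c+y^d=0$ with $p\nmid cd$; and the intersection matrices of the equations $W^p=U^aV^b(V^d-U^c)$ resolved in \cite[Section 4]{LS}. The answer is yes in all three cases, because each of the normal singularities involved has a purely inseparable regular cover of degree $p$.
\end{example}

\section{Graphs with very negative nodes}\label{sec.stable}

When $\Gamma$ has several nodes there is no grading, and we construct inseparable covers of degree $p$ one at a time. The rigidity argument in the next proof is of the kind used in the study of taut singularities \cite{Lau}.

\begin{proposition}\label{pro.step}
Assume that the minimal good resolution of $X$ has a tree of rational exceptional curves, and that $s_u\geq2r_u-2$ at every node $u$. Let $v$ be a vertex. Then there is a purely inseparable cover $X_1\to X$ of degree $p$ with the following properties.
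\begin{enumerate}[\rm (i)]
\item $X_1$ has a good resolution by rational curves, whose underlying graph is obtained from $\Gamma$ by subdividing edges and attaching chains to terminal vertices.
\item At every vertex $u$ of $\Gamma$, the number $e(u)$ is multiplied by $p$ or by $p^{-1}$. Each denominator $a$ at $u$ is replaced by $a/p$, $a$, or $pa$.
\item The number $e(v)$ is multiplied by $p$. Each denominator $a$ at $v$ is replaced by $a/\gcd(a,p)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: foliations on normal bundles.} Let $S_u$ be the total space of the normal bundle of $E_u$. Mark its fibers $F_i$ over the crossing points, and mark one further fiber if $u$ is terminal. A foliation of \emph{type I} on $S_u$ is the foliation by the fibers. A foliation of \emph{type II} is the kernel of $dg_u$, where $g_u$ is a rational function that is linear on the fibers and has divisor $E_u+\sum k_iF_i$. Such a function exists for all integers $k_i$ with $\sum k_i=s_u$.

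Give $v$ type I, and proceed outward. A neighbor of a vertex of type I receives type II, with exponent $0$ toward that vertex. At a vertex of type II one exponent is prescribed, and we choose the others so that the sum is $s_u$. Suppose that the exponent toward the next vertex $u'$ is $k_i$. If $p\mid k_i$, give $u'$ type I. Otherwise give $u'$ type II, with an exponent toward $u$ that is inverse to $k_i$ modulo $p$.

At a crossing point of $E_u$ and $E_{u'}$, take local equations $\zeta$ and $\xi$ for these curves in $X'$. They induce formal coordinates $(\xi,\zeta)$ on both $S_u$ and $S_{u'}$. If $u$ has type II, multiply the coordinate $\zeta$ on $S_u$ by a unit in $1+\xi k[[\xi]]$, so that $g_u$ becomes a constant times $\zeta\xi^{k_i}$. Do the same for $u'$. In the new coordinates the two foliations coincide.

\emph{Step 2: plumbing.} Glue the schemes $nE_u\subset S_u$ along their closed subschemes $\Spec k[\xi,\zeta]/(\xi^n,\zeta^n)$, using the new coordinates. The result is a curve $T_n$ whose complete local ring at a crossing point is $k[[\xi,\zeta]]/(\xi\zeta)^n$. The $T_n$ define a regular formal surface $\mathfrak S$ with normal crossings divisor $T_1=E$. The foliations glue to a foliation on $\mathfrak S$.

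\emph{Step 3: $\mathfrak S$ is isomorphic to the completion $\widehat X$ of $X'$ along $E$.} Give both the logarithmic structure defined by $E$. The coordinate changes of Step 1 are tangent to the identity. So the line bundles $\calO(E_u)|_E$, with their canonical sections, are the same for the two surfaces. This gives a strict morphism $T_1\to\widehat X$. Since $\widehat X$ is formally log smooth, a morphism on $T_n$ extends locally to $T_{n+1}$. By \cite[Proposition 3.9]{Kato}, the obstruction to a global extension lies in
$$
H^1\big(E,\ \Theta_{X'}(-\log E)\otimes\calO_E(-nE)\big).
$$
On $E_u$ this bundle is an extension of line bundles of degrees $n(s_u-r_u)$ and $2-r_u+n(s_u-r_u)$. For $n\geq1$ both degrees are nonnegative, by hypothesis at the nodes and by minimality elsewhere. A bundle on a tree of projective lines that is globally generated on each component has no $H^1$. We thus obtain a strict morphism $\mathfrak S\to\widehat X$. It is an isomorphism on the graded rings associated with $E$, and hence an isomorphism.

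\emph{Step 4: the cover.} By the Existence Theorem, the foliation comes from a rank one subsheaf $\mathcal F$ of $\Theta_{X'}(-\log E)$. At each closed point, $\mathcal F$ is formally the kernel of $dg$ for a monomial $g$. Here $g=\xi$ along a component $\zeta=0$ of type I, and $g=\zeta\xi^{j}$ along a component of type II, with $j=0$ at unmarked points. In particular $\mathcal F$ is $p$-closed. Put $L:=\Frac B$. The field $(L^{\mathcal F})^{1/p}$ has degree $p$ over $L$, and defines a cover $X_1\to X$.

The normalization of $X'$ in this field is formally obtained by adjoining $g^{1/p}$ and normalizing. So it has only toric singularities. They lie over the marked points, and the exceptional curves belong to their toric boundaries. Resolving them gives (i).

The ramification index and residue degree $(\varepsilon,\varphi)$ at $u$ are $(1,p)$ for type I and $(p,1)$ for type II. The pull-back of $Z_u$ is $\varepsilon$ times the corresponding divisor for $X_1$. Taking self-intersections, we find that $e(u)$ is multiplied by $\varphi/\varepsilon$. Let $\Delta$ be a branch at $u$, and let $\Delta_1$ be the branch above it. Near the crossing point, $Z_u$ is the divisor of $\zeta\xi^{\delta(\Delta)}$, and $\xi$ has order $\varphi$ along the root of $\Delta_1$. Hence
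$$
\varepsilon\,\delta(\Delta_1)\equiv\varphi\,\delta(\Delta)\pmod\ZZ .
$$
This gives (ii) and (iii).
\end{proof}

\begin{emp}\label{numbering}
Let $\Gamma$ be a $p$-spherical tree that is not a chain. If a center has valency at most two, then its neighbors are centers too. So some node is a center. Number the nodes $v_1,\dots,v_n$ so that $v_n$ is a center, and so that each $v_i$ comes before the other nodes on the path from $v_i$ to $v_n$. For $i<n$, call a branch at $v_i$ \emph{outer} if it does not contain $v_n$. By solidity, there is a least power $q_i$ of $p$ that is divisible by the denominators of all outer branches at $v_i$, with at most one exception. Set $Q_0:=1$ and $Q_i:=q_iQ_{i-1}^2$.
\end{emp}

\begin{theorem}\label{thm.stable}
Let $X$ be a singularity whose minimal good resolution has a $p$-spherical tree of rational curves. Assume that, for some numbering as in {\rm\ref{numbering}},
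\begin{equation}\label{stable}
e(v_i)\geq(2r_{v_i}-2)\,Q_{i-1}\qquad\text{for } i=1,\dots,n.
\end{equation}
Then $X$ is a $(P\times H)$-quotient singularity, where $P$ is a $p$-group and $|H|$ is prime to $p$.
\end{theorem}

\begin{proof}
We apply Proposition \ref{pro.step} repeatedly, and return to the minimal good resolution after each step. This creates no nodes, does not increase the valency of a node, and preserves the numbers $d(\Delta)$. We claim that for each $i<n$ there is a cover of degree at most $Q_i$, obtained in this way, whose nodes are among $v_{i+1},\dots,v_n$.

The case $i=0$ is trivial. Suppose that the cover for $i-1$ has been found. If $v_i$ is no longer a node, there is nothing to do. Otherwise its outer branches are arms, and all but at most one have denominator dividing $q_iQ_{i-1}$. Apply Proposition \ref{pro.step} with $v=v_i$ until these denominators equal $1$. The total degree is then at most $q_iQ_{i-1}^2=Q_i$. The arms with denominator $1$ blow down, so $v_i$ ceases to be a node.

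We must check the hypothesis of the proposition at each of these steps. By \eqref{stable}, we have $e(v_i)\geq2r_{v_i}-2$ at the start, and $e(v_i)$ only increases afterward. For $j>i$, the original number $e(v_j)$ has been divided by at most $Q_i\le Q_{j-1}$. Since $s_u\geq e(u)$, the hypothesis holds, and the claim follows.

For $i=n-1$ we obtain a cover whose only possible node is $v_n$, with $e(v_n)\geq2r_{v_n}-2$. Apply Proposition \ref{pro.step} with $v=v_n$ until all denominators at $v_n$ are prime to $p$. By \eqref{spherical}, Corollary \ref{cor.platonic} now applies.
\end{proof}

\begin{example}
Start with any chain whose weights $s_u$ are at least $2$. Attach to its vertices any number of Hirzebruch--Jung chains whose determinants are powers of $p$. Once $s_u\geq r_u$ at all nodes, the resulting tree is $p$-spherical, and $e(u)\geq s_u-r_u$. The $q_i$ are bounded by the determinants of the attached chains. So there is a constant such that, if all nodes have self-intersection below it, every singularity with this graph and rational exceptional curves is a quotient singularity.
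\end{example}

\section{Graphs without regular covers}\label{sec.obstruction}

Let $s\geq r\geq3$ be integers, and let $q$ be a power of $p$ with
\begin{equation}\label{range}
q(r-2)\geq4s.
\end{equation}
Let $\Gamma(r,s,q)$ be the tree with a vertex $v$ of self-intersection $-s$ and $r$ identical branches $\Delta_1,\dots,\Delta_r$ at $v$. The root $w_j$ of $\Delta_j$ has self-intersection $-(p+1)$. It carries two arms, a single $(-q)$-curve and a chain of $q-1$ curves of self-intersection $-2$:
$$
\begin{tikzpicture}[font=\small]
\tikzstyle{vertex}=[circle,draw,fill,inner sep=0mm,minimum size=1.1ex]
\node[vertex,label=below:{$-s$},label=above:{$v$}] (v) at (0,0) {};
\node[vertex,label=below:{$-(p+1)$},label=above left:{$w_j$}] (w) at (2,0) {};
\node[vertex,label=right:{$-q$}] (a) at (2,1.1) {};
\node[vertex,label=below:{$-2$}] (b) at (3.8,0) {};
\node[vertex,label=below:{$-2$}] (c) at (6.2,0) {};
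\node at (5,0.4) {$q-1$ vertices};
\draw[thick] (v)--(w)--(b);
\draw[thick] (w)--(a);
\draw[thick,dashed] (b)--(c);
\draw[thick,dotted] (v)--(-1,0.5);
\draw[thick,dotted] (v)--(-1,-0.5);
\end{tikzpicture}
$$
The two arms have $\delta=1/q$ and $\delta=(q-1)/q$. Hence $\delta(\Delta_j)=1/p$ and $e:=e(v)=s-r/p$. The graph is $p$-spherical with center $v$, and it has four nodes when $r=3$. For $r=2p$, $s=p^2+2$, and $q=p^4$, its determinant is a power of $p$, so that the tame fundamental group is trivial.

\begin{theorem}\label{thm.obstruction}
No singularity with graph $\Gamma(r,s,q)$ has a regular cover.
\end{theorem}

The proof is modeled on Nevanlinna's second main theorem, with a difference in place of the derivative as in \cite{HK}. The next lemma supplies many zeros of this difference, however inseparable the cover may be.

\begin{lemma}\label{lem.difference}
Let $Q,\Lambda\in k[\xi]$ be monic of degrees $n\geq1$ and $pn$. Assume that
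$$
\Lambda^q=Q^{pq}\big(1+Q^{-1}+O(\xi^{-2n})\big)\quad\text{in } k((\xi^{-1})).
$$
Then $\Lambda(\xi+\eta)-\Lambda(\xi)$ has degree greater than $pn-4n/q$ for general $\eta\in k$.
\end{lemma}

\begin{proof}
Suppose not, and put $b:=2n/q$. Let $\xi^m$ be a nonconstant monomial of $\Lambda$, and let $m_p$ be the largest power of $p$ dividing $m$. Then $\xi^{m-m_p}\eta^{m_p}$ occurs in $\Lambda(\xi+\eta)-\Lambda(\xi)$, so $m-m_p\le pn-2b$. If $m>pn-b$, it follows that $m_p>b$. This applies in particular to $m=pn$. So $pn-m$ is smaller than $b$ and divisible by a power of $p$ larger than $b$, which forces $m=pn$. Therefore $\Lambda^q=\xi^{pnq}(1+O(\xi^{-2n}))$.

Put $\zeta:=\xi^{-1}$ and write $Q^{-1}=\zeta^nW$ with $W\in1+\zeta k[[\zeta]]$. The hypothesis becomes
$$
W^{pq}\equiv1+\zeta^nW\pmod{\zeta^{2n}}.
$$
Let $p^i$ be the largest power of $p$ dividing all exponents less than $2n$ that occur in $\zeta^nW$. One of these exponents is $n$, so $p^i$ divides all exponents less than $n$ in $W$. Then $p^{i+1}$ divides all exponents less than $2n$ in $W^{pq}$. This contradicts the congruence.
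\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.obstruction}]
Suppose that $\Spec A\to X$ is a regular cover. By Corollary \ref{cor.necessary}, all exceptional curves are rational.

\emph{Step 1: functions on $X$.} Since $s_u\geq r_u$ for all $u$, the fundamental cycle is $E$, and $X$ is rational \cite{Art66}. So every divisor on $X'$ of degree zero on all $E_u$ is principal \cite[Theorem 12.1]{Lip}. Let $C_0$ and $C_\infty$ be curve germs transversal to $E_v$ at two general points, and let $F$ be a function with divisor $C_0-C_\infty$. It maps $E_v$ isomorphically to $\PP^1$, and takes distinct constant values $c_j$ on the branches $\Delta_j$. Put $F_j:=F-c_j$. Its divisor of zeros $V_j$ meets $E$ only in $\Delta_j$, and equals $E_{w_j}$ near $E_v$.

For $M$ sufficiently divisible, let $\tau$ be a function with divisor $M(Z_v+eC_\infty)$, and put $G_j:=F_j^M/\tau^p$. Near $\Delta_j$, the divisor of $G_j$ is $M(V_j-pZ_v)$. Its coefficient along $E_{w_j}$ is zero. Its coefficients on the two arms are nonnegative, by negative-definiteness. So $E_v$ is the only pole of $G_j$ near $\Delta_j$.

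Let $z$ be the coordinate on $E_{w_j}$ with values $\infty$, $0$, and $-1$ at $E_v$, at the $(-q)$-curve, and at the chain. The restriction of $G_j$ to $E_{w_j}$ is a polynomial in $z$ of degree $pM$. Its orders of vanishing, divided by $M$, are congruent modulo $\ZZ$ to $-1/q$ at $z=0$, to $1/q$ at $z=-1$, and to $0$ elsewhere. Up to a constant factor we thus have
\begin{equation}\label{restriction}
G_j|_{E_{w_j}}=R_j(z)^M(1+z^{-1})^{M/q},
\end{equation}
where $R_j\in k(z)$ and $R_j=z^p(1+O(z^{-1}))$.

Let $g\in A$ be an equation for the pull-back of $C_\infty$. Then $\tau$ is a unit times $g^{Me}$, and $f_j:=gF_j$ lies in $A$. Choose the parameters $x,y$ of $A$ so that $y$ does not divide $gf_1\cdots f_r$.

\emph{Step 2: a disc.} Let $K$ be a completed algebraic closure of $k((y))$, and let $\mathbb D$ be the Berkovich open disc $|x|<1$ over $K$. We use the basic potential theory of \cite{BR}. Each point of $\mathbb D$ induces a semivaluation on $B$, which has a center on $E\subset X'$. The points whose center lies in a given closed subset of $E$ form an open subset of $\mathbb D$.

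Let $\Omega\subset\mathbb D$ be the open set of points with center on $E_v$. It contains all zeros of $g$, and no zero of any $f_j$. Let $S$ be the set of points whose center is the generic point of some $E_{w_j}$. The boundary of $\Omega$ in $\mathbb D$ lies in $S$, because the closure of any other center outside $E_v$ is disjoint from $E_v$. The points of $S$ are the extensions to $K$ of the divisorial valuations of $A$ over the $w_j$. So $S$ is finite and nonempty, and consists of Gauss points of closed discs. At a point of $S$ over $w_j$ we have $|G_j|=1$, and so
\begin{equation}\label{values}
|F_j|=|g|^{pe}<1,\qquad |F_i|=1\quad\text{for } i\neq j.
\end{equation}
Let $P\in S$ be a point whose closed disc $\mathbb D_0$ has the least radius $\rho$. We may assume that $P$ lies over $w_1$.

\emph{We claim that $\mathbb D_0$ does not meet $\Omega$.} Otherwise some open residue disc $\mathbb D'$ of $\mathbb D_0$ meets $\Omega$. It contains no point of $S$, so $\mathbb D'\subset\Omega$. At the points of $\mathbb D'$ near $P$ we have $|F_1|<1$. Their center is therefore $E_v\cap E_{w_1}$, and $|G_1|>1$ there. Since $|G_1(P)|=1$, the function $G_1$ has a pole in $\mathbb D'$, and this pole is a zero of $g$. But $|f_2|=|g|$ near $P$, so $f_2$ and $g$ have equally many zeros in $\mathbb D'$. Thus $f_2$ has a zero in $\Omega$, which is impossible.

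\emph{Step 3: a translation.} By the claim, $g$ and $\tau$ have no zeros on $\mathbb D_0$. So $F_1$ is analytic on $\mathbb D_0$ with $|F_1|<1$, and $f_2,\dots,f_r$ have no zeros there. Let $\xi$ be an affine coordinate identifying $\mathbb D_0$ with the closed unit disc. After scaling by constants, $\tau$ has reduction $1$, and $F_1$ has a monic polynomial $\Lambda\in k[\xi]$ as its reduction.

Let $Q\in k(\xi)$ be the image of $z$ in the residue field of $P$. Up to a constant, $\Lambda^M$ is the polynomial \eqref{restriction} evaluated at $Q$. Hence $Q$ is a polynomial, of some degree $n\geq1$, and $\deg\Lambda=pn$. After rescaling $\xi$ and renormalizing $\Lambda$, we may assume that both are monic. Then $\Lambda^q=R_1(Q)^q(1+Q^{-1})$, and Lemma \ref{lem.difference} applies.

Let $\sigma$ be the translation $\xi\mapsto\xi+\eta$, with $\eta\in k$ general. It translates $x$ by an element of absolute value $\rho$. So it preserves $\mathbb D$, and it fixes every point of $S$, by the minimality of $\rho$. The function
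$$
J:=g\cdot(g\circ\sigma)\cdot(F\circ\sigma-F)=g\cdot(f_1\circ\sigma)-f_1\cdot(g\circ\sigma)
$$
is analytic on $\mathbb D$, with $|J|\leq1$. For every $j$ we have $F\circ\sigma-F=F_j\circ\sigma-F_j$. So \eqref{values} gives
\begin{equation}\label{estimate}
|J|\le|g|^{2+pe}\quad\text{on } S.
\end{equation}
Put $\theta:=1-4/(pq)$. By Lemma \ref{lem.difference}, equality holds in \eqref{estimate} at $P$, and $J$ has more than $\theta pn$ zeros in $\mathbb D_0$. The function $f_1$ has exactly $pn$ zeros there.

\emph{Step 4: the maximum principle.} Put $\kappa:=r-2-4s/q$, which is nonnegative by \eqref{range}, and define
$$
\Psi:=\log|J|+\kappa\log|g|-\theta\sum_{j=1}^r\log|f_j|.
$$
This function is subharmonic on $\Omega$, since the $f_j$ have no zeros there. On $S$, formulas \eqref{values} and \eqref{estimate} give
$$
\Psi\le\big(2+pe+\kappa-\theta(r+pe)\big)\log|g|=0,
$$
where we used $r+pe=ps$. As $|x|\to1$, the values $|g|$ and $|f_j|$ tend to $1$ by Weierstrass preparation, so that $\limsup\Psi\le0$. The maximum principle \cite[Chapter 8]{BR} now shows that $\Psi\leq0$ on $\Omega$.

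Consider finally the Gauss points of the discs slightly larger than $\mathbb D_0$. Along this path, the slope of the logarithm of the absolute value of an analytic function is its number of zeros in $\mathbb D_0$. By Step 3, $\Psi(P)=0$ and $\Psi$ has positive slope, so $\Psi>0$ at these points. We also have $|F_1|<1$ and $|G_1|>1$ there. Their center thus lies on $\Delta_1$ and on a pole of $G_1$, hence on $E_v$. So these points belong to $\Omega$, a contradiction.
\end{proof}

\end{document}
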